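\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Rm}{\mathbb R}
\newcommand{\Zm}{\mathbb Z}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}

\title{Quenching of Reaction by Buoyancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study an ignition type reaction in a horizontal channel with insulating
walls, coupled to the flow that it generates through buoyancy. We prove that
strong buoyancy extinguishes every flame of finite size. The flow may be any
Leray--Hopf solution of the two- or three-dimensional Navier--Stokes--Boussinesq
system with no-slip walls, and there is no restriction on the Prandtl number,
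the width of the channel or the reaction rate. When the flow obeys the Stokes or
the Darcy law, we find the quenching threshold up to constants: at Rayleigh
number $A$, flames shorter than $c\sqrt A$ die, while flames longer than
$C\sqrt A$ invade the channel. The main difficulty at a finite Prandtl number is
to show that the Reynolds stress cannot hold the hot fluid together. This is
done by an interaction inequality built from the displacement field of a bent
beam.
\end{abstract}

\section{Introduction}

A flow can blow out a flame. If a reaction runs only above an ignition
temperature, it stops for good once advection and diffusion have brought the
temperature below that value everywhere. The flow has to achieve this in
competition with the heat release, so the problem is one of quantitative decay
in the $L^\infty$ norm over a limited time.

For prescribed flows this effect is by now understood rather well. In a fluid at
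rest small flames die and large ones propagate \cite{Kanel}. A shear flow without
large plateaus quenches a flame of length $L$ at an amplitude of order $L$
\cite{CKR,KZ}. Fannjiang, Kiselev and Ryzhik \cite{FKR} proved that a cellular
flow with small cells does so at an amplitude of order $L^4\ln L$, and that a
flow with large cells may fail at every amplitude. The logarithm was removed by
Zlato\v s \cite{Z1}, and general criteria in terms of the dynamics of the flow
were found in \cite{CKRZ,Z2}. All these results rely on knowing the flow in
advance.

Much of the motion around an actual flame is produced by the flame itself, most
simply because hot fluid is light. This leads to the reactive Boussinesq system.
Its traveling fronts were constructed in \cite{BCR,CLR,LM}, and bounds on the
burning rate and stability results for weak gravity were obtained in
\cite{BCR,CKR2,LR}. Quenching by a self-generated flow has been established, as
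far as we know, in two situations. Constantin, Novikov and Ryzhik \cite{CNR}
considered a Stokes flow in a bounded domain with a cold boundary, where strong
gravity carries the heat to the walls and it is lost there. Constantin,
Roquejoffre, Ryzhik and Vladimirova \cite{CRRV} replaced the fluid equations by
the one-dimensional Burgers equation, whose flow is compressible; see also
\cite{BH}. A related effect is the suppression of chemotactic blow-up by
buoyancy, proved by Hu, Kiselev and Yao \cite{HKY} for the Darcy law, and by Hu
\cite{Hu} for the two-dimensional Navier--Stokes equations with a viscosity that
grows with the buoyancy. The present paper asks whether an incompressible flow
driven by the flame can put it out when no heat leaves the fluid. Our main
result, Theorem~\ref{thm3} below, is that in a horizontal channel sufficiently
strong buoyancy always does, whatever the viscosity.

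The channel is $D=\Rm_x\times\Omega_y\subset\Rm^d$, $d=2$ or $3$, where $\Omega$
is a smooth bounded connected domain. The axis $\be_1$ is horizontal, that is,
orthogonal to the upward unit vector $\be$. We write $z=\be\cdot y$ for the
height, with $0\le z\le H$ in $\Omega$, and $u_1=u\cdot\be_1$, $w=u\cdot\be$ for
the axial and vertical velocities. The temperature satisfies
\begin{equation}\label{eq-T}
T_t+u\cdot\nabla T=\Delta T+Mf(T),\qquad \partial_nT=0\ \hbox{ on }\partial D,
\qquad T(0)=T_0,
\end{equation}
with $M>0$ and $0\le T_0\le1$. As in \cite{FKR}, the nonlinearity is Lipschitz on
$[0,1]$, and for some $\theta_0\in(0,1)$
\begin{equation}\label{eq-f}
f=0\ \hbox{ on }[0,\theta_0]\cup\{1\},\qquad 0<f(T)\le T\ \hbox{ on }(\theta_0,1).
\end{equation}
The velocity solves
\begin{equation}\label{eq-NS}
\frac1\sigma\,(u_t+u\cdot\nabla u)-\Delta u+\nabla p=AT\be,\qquad
\nabla\cdot u=0,\qquad u=0\ \hbox{ on }\partial D .
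\end{equation}
Here $A\ge1$ is the Rayleigh number and $\sigma>0$ is the Prandtl number. We also
consider two laws without inertia, the Stokes law, which corresponds to
$\sigma=\infty$, and the Darcy law:
\begin{align}
-\Delta u+\nabla p&=AT\be,& \nabla\cdot u&=0,& u&=0\ \hbox{ on }\partial D,
\label{eq-S}\\
u+\nabla p&=AT\be,& \nabla\cdot u&=0,& u\cdot n&=0\ \hbox{ on }\partial D.
\label{eq-D}
\end{align}
In both cases $u$ is the uniformly locally bounded solution with no net flux,
$\int_\Omega u_1\,dy=0$. With these two laws we take $T_0$ uniformly H\"older
continuous. Standard elliptic and parabolic theory then provides global
solutions with $u$ bounded and $T$ uniformly continuous, and these are the
solutions we consider. Throughout the paper, $c$ and $C$ denote positive
constants that depend only on $\Omega$, $M$ and $f$.

The first theorem says that at a given Rayleigh number a long enough flame
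survives.

\begin{theorem}\label{thm1}
Let $u$ be given by \eqref{eq-S} or \eqref{eq-D}. There are $C,c>0$ such that if
$T_0=1$ on $[-L,L]\times\Omega$ with $L\ge C\sqrt A$, then $T\to1$ as
$t\to+\infty$, uniformly in the region $|x|\le c\sqrt A\,t$.
\end{theorem}

The second theorem shows that the length $\sqrt A$ is the true threshold.

\begin{theorem}\label{thm2}
Let $u$ be given by \eqref{eq-S} or \eqref{eq-D}. There are $C,c>0$ such that if
$\int_DT_0\le c\sqrt A$, then $T\le\theta_0$ in $D$ for all $t\ge C\ln(2A)$, and
$T\to0$ as $t\to+\infty$, uniformly in $D$.
\end{theorem}

Thus the Rayleigh number needed to quench a flame of length $L$ is of order
$L^2$. Formally, such a flame drives a gravity current with velocity $A/L$, which
spreads it within one reaction time precisely when $L^2\lesssim A$. The proof
also shows that the speed in Theorem~\ref{thm1} has the correct order
(Corollary~\ref{cor-speed}), in agreement with the computations of \cite{RGMD}
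for autocatalytic fronts.

We now turn to the full system \eqref{eq-T}, \eqref{eq-NS}. By a Leray--Hopf
solution we mean a weak solution such that, on bounded time intervals,
$0\le T\le1$, $T\in L^\infty_tL^1\cap L^2_tH^1$, the velocity
$u\in L^\infty_tL^2\cap L^2_tH^1_0$ is weakly continuous in $L^2$, and for all
$t>0$
\begin{equation}\label{eq-energy}
\frac1{2\sigma}\|u(t)\|_2^2+\int_0^t\|\nabla u\|_2^2\,ds\le
\frac1{2\sigma}\|u_0\|_2^2+A\int_0^t\!\!\int_DTw .
\end{equation}
Such solutions are produced by the usual Galerkin construction. We assume neither
uniqueness nor any further regularity.

\begin{theorem}\label{thm3}
Let $\sigma>0$, $A\ge3$ and $L\ge1$. Assume that $\int_DT_0\le L$ and
$\|u_0\|_2^2\le\sigma AL$. Then every Leray--Hopf solution of \eqref{eq-T},
\eqref{eq-NS} satisfies
\begin{equation}\label{eq-main}
\|T(2)\|_{L^\infty(D)}\le
C\left(\frac{(1+\sigma^{-1})L^4}{(\ln A)^{1/10}}\right)^{1/6}.
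\end{equation}
In particular, if $\ln A\ge C(1+\sigma^{-1})^{10}L^{40}$, then no reaction takes
place after the time $t=2$, and $\|T(t)\|_\infty\le CLt^{-1/2}$ for $t\ge3$.
\end{theorem}

No analogue of the small cell condition of \cite{FKR} appears here: the channel
may be arbitrarily wide compared with the flame thickness $M^{-1/2}$. The Prandtl
number stays fixed as $A\to\infty$, so the Reynolds number is not restricted. We
do not expect the bound on $A$ in Theorem~\ref{thm3} to be sharp, and we do not
know whether the law $A\sim L^2$ persists at a fixed Prandtl number.

All three proofs begin with the balance of potential energy, which limits the
work that buoyancy can do. This balance was used for horizontal convection by
Paparella and Young \cite{PY}, and for chemotaxis in \cite{HKY}. Without inertia
it shows that the temperature varies along the channel only on the scale
$\sqrt A$. The new points in Theorems~\ref{thm1} and \ref{thm2} are a monotone
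local functional and a local bound on the heat flux that loses nothing in $A$.

With inertia there is a serious obstacle. A vortex can trap light fluid in its
core, and by \cite{FKR} a large closed cell keeps burning however fast it turns.
The potential energy balance allows a Reynolds stress of size $A\sqrt{\ln A}$,
which exceeds the buoyancy force. We therefore test the momentum equation with a
flow that lifts the hot fluid but barely feels this stress. In the interior it is
the displacement of a gently bent Euler--Bernoulli beam, which is nearly a rigid
motion. Near the wall it is cut off logarithmically, following Hopf
\cite{Hopf}. Its shape is determined by the temperature itself, as in the
interaction Morawetz inequalities of dispersive equations \cite{CKSTT}. Together
these choices gain a factor $(\ln A)^{-3/5}$, which is enough.

Theorem~\ref{thm1} is proved in Section~\ref{sec-absence} and Theorem~\ref{thm2}
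in Section~\ref{sec-stokes}. Section~\ref{sec-NS} contains the proof of
Theorem~\ref{thm3}; from the preceding sections it uses only
Lemma~\ref{lem-nash}. We write $Q_j=(j,j+1)\times\Omega$ for $j\in\Zm$, and
$r(y)={\rm dist}(y,\partial\Omega)$.

\section{Absence of quenching for large flames}\label{sec-absence}

In this section and the next, $u$ is given by \eqref{eq-S} or \eqref{eq-D}. The
flow depends on the solution, so we cannot construct a sub-solution. Instead we
follow averages of $T$ over windows of length comparable to $\sqrt A$, and show
that they cannot drop to the ignition temperature. We then pass from averages to
pointwise convergence.

For $K\ge1$ and $\xi\in\Rm$ set
\[
R=K\sqrt A,\qquad \chi(x)=\sech\Big(\frac xR-\xi\Big),\qquad
\av g=\av g_\xi=\frac1{\pi R|\Omega|}\int_D\chi g .
\]
Then $\av1=1$, $|\chi'|\le\chi/R$ and $|\chi''|\le\chi/R^2$. The constants in this
section do not depend on $K$. We abbreviate
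\[
a=\av T,\qquad G=\av{|\nabla T|^2},\qquad E=A^{-1}\av{|u|^2}.
\]
For a smooth function $\beta$, equation \eqref{eq-T} gives
\begin{equation}\label{eq-beta}
\frac d{dt}\av{\beta(T)}=-\av{\beta''(T)|\nabla T|^2}+M\av{\beta'(T)f(T)}
+\Big\langle\beta(T)\,\frac{u_1\chi'+\chi''}{\chi}\Big\rangle .
\end{equation}
The first lemma is the local balance of potential energy.

\begin{lemma}\label{lem-pot}
There exists $K_0\ge1$, depending only on $\Omega$, such that for $K\ge K_0$
\begin{equation}\label{eq-pot}
\frac d{dt}\av{zT}\ge cE-\av{|\nabla T|}-CK^{-2}a .
\end{equation}
\end{lemma}
{\bf Proof.} Let $\mathcal B$ be a bounded right inverse of the divergence, from
mean zero functions in $L^2(\Omega)$ to $H^1_0(\Omega;\Rm^{d-1})$; see
\cite[Chapter III]{Galdi}. Since the net flux vanishes, we may set
\[
v=\chi u-\chi'\,\big(0,\mathcal B[u_1(x,\cdot)]\big).
\]
This field is divergence free, satisfies the same boundary condition as $u$, and
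decays exponentially. On every cross-section we have
$\|v-\chi u\|_{L^2(\Omega)}\le CR^{-1}\chi\|u\|_{L^2(\Omega)}$. In the Stokes case
the Poincar\'e inequality also gives
$\|\nabla v-\chi\nabla u\|_{L^2(\Omega)}\le CR^{-1}\chi\|\nabla u\|_{L^2(\Omega)}$.
Testing \eqref{eq-S} with $v$ we obtain
\[
(1-CR^{-1})\av{|\nabla u|^2}\le A\av{Tw}+CAR^{-1}\av{T^2}^{1/2}\av{|u|^2}^{1/2}.
\]
In the Darcy case the same inequality holds with $\av{|u|^2}$ on the left. We have
$R\ge K$, $AR^{-2}=K^{-2}$ and $T^2\le T$. Hence, in both cases,
$\av{Tw}\ge cE-CK^{-2}a$ when $K$ is large. On the other hand,
\[
\frac d{dt}\av{zT}=\av{Tw}-\av{\partial_zT}+M\av{zf(T)}
+\Big\langle zT\,\frac{u_1\chi'+\chi''}{\chi}\Big\rangle .
\]
The reaction term is non-negative, and the last term is at most
$CK^{-1}(aE)^{1/2}+CK^{-2}a$ in absolute value. Young's inequality now gives
\eqref{eq-pot}. $\Box$

\medskip
Next we introduce a one-dimensional temperature profile. Fix a smooth
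$\omega(x)\ge0$, supported in $[-2,2]$ and positive on $[-1,1]$. Let $b_0(y)$ be a
multiple of the square of a smooth defining function of $\Omega$, so that
$b_0\ge cr^2$ in $\Omega$, while $b_0$ and $\nabla b_0$ vanish on
$\partial\Omega$. Normalize both functions to have integral one, and put
\[
S(t,x)=\int_D\omega(x-x')b_0(y)T(t,x',y)\,dx'dy .
\]

\begin{lemma}\label{lem-S}
At every time we have
\begin{equation}\label{eq-S1}
\av{|T-S|^2}\le CG,\qquad \av{|\partial_xS|^2}\le CE/A,
\end{equation}
and
\begin{equation}\label{eq-S2}
\int_{Q_j}T\le CS(x)^{1/3}\qquad\hbox{for all }x\in[j,j+1].
\end{equation}
\end{lemma}
{\bf Proof.} The first bound in \eqref{eq-S1} follows from the Poincar\'e
inequality on the sets $(j-2,j+3)\times\Omega$, on each of which $\chi$ varies by
a bounded factor. For the second, fix $x$ and let
$\Psi(x',y)=\omega(x-x')b_0(y)$. The field
$\varphi=-\partial_z\Psi\,\be_1+\partial_{x'}\Psi\,\be$ is divergence free and
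vanishes on $\partial D$, and $\int T\varphi\cdot\be=-\partial_xS(x)$. Therefore
$A\,\partial_xS(x)$ equals $\int u\cdot\Delta\varphi$ in the Stokes case and
$-\int u\cdot\varphi$ in the Darcy case. This gives
\[
|\partial_xS(x)|\le CA^{-1}\|u\|_{L^2((x-2,x+2)\times\Omega)},
\]
and it remains to square and average. Finally, considering the regions $r\le s$
and $r>s$ separately, we find $\int_{Q_j}T\le Cs+Cs^{-2}S(x)$ for any $s>0$. This
implies \eqref{eq-S2}. $\Box$

\medskip
Set $\eta=(1-\theta_0)/8$. In a partly burned window, either the flow is strong
or the reaction zone is long.

\begin{lemma}\label{lem-burn}
If $\theta_0+\eta\le a\le1-\eta$, then
\[
\av{f(T)}+G\ge c\min\Big\{1,\frac1{K^2E}\Big\}.
\]
\end{lemma}
{\bf Proof.} Let $J=[\theta_0+\eta/4,1-\eta/4]$. At a point where $S\in J$ we have
either $f(T)\ge c$ or $|T-S|\ge\eta/8$. Hence, by \eqref{eq-S1},
\begin{equation}\label{eq-J}
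\av{\mathbf 1_{\{S\in J\}}}\le C\big(\av{f(T)}+G\big).
\end{equation}
We may assume that $G$ is so small that $|\av S-a|\le\eta/4$, since otherwise
there is nothing to prove. Choose $N=N(\eta)$ so that the complement of the
interval $I=\{|x/R-\xi|\le N\}$ has weight at most $\eta/8$. Then
$\max_IS\ge\theta_0+\eta/2$ and $\min_IS\le1-\eta/2$. Thus
$S(x_0)\in[\theta_0+\eta/2,1-\eta/2]$ for some $x_0\in I$. If $|x-x_0|\le R$, then
\eqref{eq-S1} gives
\[
|S(x)-S(x_0)|^2\le C|x-x_0|\,\frac{RE}A=C\,\frac{|x-x_0|}R\,K^2E .
\]
So $S\in J$ on an interval around $x_0$ of length $cR\min\{1,1/(K^2E)\}$. On this
interval $\chi\ge c$, and the claim follows from \eqref{eq-J}. $\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{thm1}.} Consider the functional
\[
F(t,\xi)=\av{T-\eta T^2+K^{-1}zT}_\xi .
\]
For large $K$ we have $|F-a|\le2\eta$ and $|\partial_\xi F|\le2$. We apply
\eqref{eq-beta} with $\beta(T)=T-\eta T^2$. Since $u_1$ has mean zero on every
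cross-section, we may subtract from $\beta(T)$ its cross-sectional mean in the
term containing $u_1$. That term is then bounded by $CK^{-1}(GE)^{1/2}$. Adding
$K^{-1}$ times \eqref{eq-pot}, we get
\[
\partial_tF\ge c\av{f(T)}+2\eta G+cK^{-1}E-K^{-1}G^{1/2}-CK^{-1}(GE)^{1/2}-CK^{-2}.
\]
The two terms with square roots add up to at most $\eta G+CK^{-2}(1+E)$. Hence for
large $K$
\[
\partial_tF\ge c\big(\av{f(T)}+G+K^{-1}E\big)-CK^{-2}.
\]
Note that $\min\{1,1/(K^2E)\}+E/K\ge K^{-3/2}$ for all $E\ge0$. By
Lemma~\ref{lem-burn} we can therefore fix $K$ and $s_0>0$, both independent of
$A$, so that
\begin{equation}\label{eq-F}
\partial_tF\ge3s_0\qquad\hbox{whenever}\qquad
\theta_0+3\eta\le F\le\theta_0+5\eta .
\end{equation}
If $L/R$ exceeds a suitable constant, then $a(0,0)\ge1-\eta$, and so
$F(0,0)\ge\theta_0+5\eta$. For $|s|\le s_0$, the function $t\mapsto F(t,st)$ is
increasing while it lies in the range \eqref{eq-F}. Thus it stays above
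$\theta_0+4\eta$, and
\begin{equation}\label{eq-cone}
\av{T(t)}_\xi\ge\theta_0+2\eta\qquad\hbox{for all }t\ge0,\ |\xi|\le s_0t .
\end{equation}

It remains to obtain pointwise convergence, and here $A$ is fixed. Let
$\mathcal S$ be the set of functions $0\le\tilde T\le1$ on $\Rm\times\overline D$
that solve the equation and the boundary condition in \eqref{eq-T} with some
drift bounded by $\|u\|_\infty$, and satisfy
$\av{\tilde T(t)}_\xi\ge\theta_0+2\eta$ for all $t,\xi\in\Rm$. This set is
invariant under shifts in $t$ and $x$. By parabolic estimates it is compact for
locally uniform convergence. Hence the infimum $\theta_*$ of all values of all
its members is attained by some $\tilde T\in\mathcal S$ at some point. Since
$f\ge0$, the strong maximum principle for the Neumann problem shows that
$\tilde T\equiv\theta_*$ at all earlier times. Then $f(\theta_*)=0$ and
$\theta_*>\theta_0$, so $\theta_*=1$.

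If $t_n\to\infty$ and $|x_n|\le s_0Rt_n/2$, then by \eqref{eq-cone} every limit of
the shifts $T(t_n+\cdot\,,x_n+\cdot\,,\cdot)$ belongs to $\mathcal S$, and hence
equals one. This proves Theorem~\ref{thm1}. $\Box$

\section{Quenching by Stokes and Darcy flows}\label{sec-stokes}

The proof of Theorem~\ref{thm2} has three steps. We first recall the decay
estimates that hold in any incompressible flow. We then show that the heat
content of a window cannot grow quickly, even when it is very small. It will
follow that for most times the hot set is thin in every cell $Q_j$, and diffusion
then destroys it at an exponential rate.

\subsection{Decay estimates independent of the flow}

The following lemma goes back to Nash \cite{Nash}; for a periodic strip it is
\cite[Lemma 3.1]{FKR}.

\begin{lemma}\label{lem-nash}
Let $u$ be divergence free, and either bounded and tangent to $\partial D$, or in
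$L^2_{loc}([0,\infty);H^1_0(D))$. Let $\phi$ be the bounded solution of
$\phi_t+u\cdot\nabla\phi=\Delta\phi$ with the Neumann boundary condition and with
data $0\le\phi_0\in L^1\cap L^\infty$. Then
\[
\|\phi(1)\|_\infty\le C\|\phi_0\|_2,\qquad
\|\phi(t)\|_\infty\le Ct^{-1/2}\|\phi_0\|_1\quad\hbox{for }t\ge1,
\]
where $C$ depends only on $\Omega$.
\end{lemma}
{\bf Proof.} The Poincar\'e inequality on pieces of $D$ of diameter about $s$
gives
\[
\|\phi\|_2^2\le Cs^2\|\nabla\phi\|_2^2+C(s^{-d}+s^{-1})\|\phi\|_1^2,\qquad s>0 .
\]
We insert this, with $s=c\sqrt t$, into
$\frac d{dt}\|\phi\|_2^2=-2\|\nabla\phi\|_2^2$, and use the conservation of mass.
The result is
$\frac d{dt}(t^2\|\phi\|_2^2)\le Ct(t^{-d/2}+t^{-1/2})\|\phi_0\|_1^2$. So the
solution operator has norm at most $C(t^{-d/2}+t^{-1/2})^{1/2}$ from $L^1$ to
$L^2$. The adjoint problem has the same form, which gives the same bound from
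$L^2$ to $L^\infty$, and both claims follow. An unbounded $u$ is approximated in
$L^2_tL^2$ by smooth flows $u_n$. The corresponding solutions converge, because
$\|\phi_n(t)-\phi(t)\|_2^2\le\|\phi_0\|_\infty^2\int_0^t\|u_n-u\|_2^2\,ds$. $\Box$

\medskip
We will also use two consequences of the comparison principle. First,
$T(t_0+t)\le e^{Mt}\phi(t)$, where $\phi$ starts from $T(t_0)$. Second, if
$T(t_0)\le\theta_0$, then $T\le\theta_0$ at all later times, and $T$ solves the
linear equation from then on. For weak solutions both facts follow by testing the
equation for the difference with its positive part.

\subsection{The local heat balance}

For the rest of this section we fix $K=K_0$, so $R$ is comparable to $\sqrt A$.
On the interval $|x/R-\xi|\le2$ we have $\int S\,dx\le CRa$, and
$\int|\partial_xS|^2dx\le CE/R$ by \eqref{eq-S1}. Hence the minimum of $S$ on this
interval is at most $Ca$, and the oscillation of $S^{3/2}$ is at most
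$C(aE)^{1/2}$. Therefore
\begin{equation}\label{eq-supS}
S(x)\le C\big[a(1+E)\big]^{1/3}\qquad\hbox{for }|x/R-\xi|\le2 .
\end{equation}
Denote by $W_\xi=\{|x/R-\xi|\le1\}\times\Omega$ the window centered at $R\xi$. The
next lemma bounds the heat flux linearly in terms of the heat content.

\begin{lemma}\label{lem-flux}
Let $\mathcal J$ be a time interval of length $\tau\le1$, and assume that
$a(t,\xi)\le\alpha\le1$ for $t\in\mathcal J$. Then
\[
\int_{\mathcal J}E(t,\xi)\,dt\le C,\qquad
Z:=\int_{\mathcal J}\frac1R\int_{W_\xi}\frac{T|u|}{\sqrt A}\;dt\le C\tau^{1/3}\alpha .
\]
\end{lemma}
{\bf Proof.} Let $\nu=1/75$, $g=T^{(1+\nu)/2}$ and $I=\av{|\nabla g|^2}$. We apply
\eqref{eq-beta} with $\beta=(T+\delta)^{1+\nu}$ and let $\delta\to0$. This gives
\[
\int_{\mathcal J}I\,dt\le C\alpha+C\alpha^{1/2}\Big(\int_{\mathcal J}E\,dt\Big)^{1/2}.
\]
By the Cauchy--Schwarz and Jensen inequalities,
$\av{|\nabla T|}\le C\av{T^{1-\nu}}^{1/2}I^{1/2}\le C\alpha^{(1-\nu)/2}I^{1/2}$.
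Thus \eqref{eq-pot} yields
\[
\int_{\mathcal J}E\,dt\le C\alpha+C\alpha^{(1-\nu)/2}\Big(\int_{\mathcal J}I\,dt\Big)^{1/2}.
\]
Both integrals are finite, since $u$ is bounded. Adding the two inequalities, we
obtain
\begin{equation}\label{eq-IE}
\int_{\mathcal J}(I+E)\,dt\le C\alpha^{1-\nu},
\end{equation}
which contains the first claim.

To make up for the loss of $\alpha^{\nu}$, we show that
$Y=R^{-1}\int_{W_\xi}T^2$ is superlinear in $\alpha$. Since $T^2\le g^3$ and
$g^2\le T$, the embedding $H^1(Q_j)\subset L^4(Q_j)$ gives
\[
\int_{Q_j}T^2\le\|g\|_{L^2(Q_j)}\|g\|_{L^4(Q_j)}^2\le
C\Big(\int_{Q_j}T\Big)^{1/2}\int_{Q_j}\big(|\nabla g|^2+T\big).
\]
We sum over the cells that meet $W_\xi$, and use \eqref{eq-S2} and
\eqref{eq-supS}. This leads to $Y\le C[a(1+E)]^{1/18}(I+a)$. We also have
$Y\le Ca$. The geometric mean of these two bounds, with weights $18/19$ and
$1/19$, is
\[
Y\le C\alpha^{2/19}(1+E)^{1/19}(I+a)^{18/19}.
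\]
By H\"older's inequality and \eqref{eq-IE},
$\int_{\mathcal J}Y\,dt\le C\alpha^{(20-18\nu)/19}$. Trivially,
$\int_{\mathcal J}Y\,dt\le C\tau\alpha$ as well. Now
$Z^2\le C\int_{\mathcal J}Y\,dt\int_{\mathcal J}E\,dt$, and our choice of $\nu$
gives
\[
Z^2\le C\alpha^{2+2\nu}\qquad\hbox{and}\qquad Z^2\le C\tau\alpha^{2-\nu}.
\]
Taking the geometric mean with weights $1/3$ and $2/3$ finishes the proof. $\Box$

\begin{lemma}\label{lem-barrier}
There exists $\tau\in(0,1]$, independent of $A$, with the following property. Let
$B>0$ satisfy $B(\xi')\le e^{|\xi-\xi'|/2}B(\xi)$ for all $\xi,\xi'$. If
$a(t_0,\cdot)\le B$, then $a(t,\cdot)\le2B$ for all $t\in[t_0,t_0+\tau]$.
\end{lemma}
{\bf Proof.} Replacing $B$ by $B+\delta$ and letting $\delta\to0$ at the end, we may
assume that $N=\sup a/B$ is finite, where the supremum is over
$[t_0,t_0+\tau]\times\Rm$. By \eqref{eq-beta} with $\beta(T)=T$,
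\[
\partial_ta(t,\xi)\le Ca(t,\xi)+C\sum_{j\in\Zm}e^{-|j|}\,
\frac1R\int_{W_{\xi+j}}\frac{T|u|}{\sqrt A}.
\]
We apply Lemma~\ref{lem-flux} at $\xi+j$, with
$\alpha=\min\{1,Ne^{|j|/2}B(\xi)\}$. It follows that
$a(t,\xi)\le B(\xi)+C\tau^{1/3}NB(\xi)$, so $N\le1+C\tau^{1/3}N$. It suffices to
choose $\tau$ with $C\tau^{1/3}\le1/2$. $\Box$

\medskip
From now on $\tau$ is the time given by this lemma.

\begin{corollary}\label{cor-speed}
If $T_0$ vanishes for large positive $x$, then $T\to0$ as $t\to+\infty$, uniformly
in the region $x\ge C\sqrt A\,t$.
\end{corollary}
{\bf Proof.} We have $a(0,\xi)\le\Gamma e^{-\xi/2}$ for some $\Gamma$ that depends
on the data. Iterating Lemma~\ref{lem-barrier}, we get
$a(t,\xi)\le\Gamma\,2^{1+t/\tau}e^{-\xi/2}$. This tends to zero uniformly in
$\xi\ge2t/\tau$, and $T$ is uniformly continuous. $\Box$

\subsection{Proof of Theorem \ref{thm2}}

Let
\[
g=(T-\theta_0/2)_+,\qquad h(t)=\int_Dg^2,\qquad m(t)=A^{-1/2}\int_DT .
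\]
By \eqref{eq-f} we have $f(T)\le Cg^2\le Cg$. Therefore
\begin{equation}\label{eq-hm}
h'\le-2\int_D|\nabla g|^2+C_1h,\qquad m'\le CA^{-1/2}h,\qquad h\le\sqrt A\,m .
\end{equation}
Call a time good if $\sup_xS\le s_*$, where $s_*$ is a small constant, and bad
otherwise. At a good time, \eqref{eq-S2} shows that
$|\{g>0\}\cap Q_j|\le Cs_*^{1/3}$ for every $j$. By the H\"older and Sobolev
inequalities,
\[
\int_{Q_j}g^2\le Cs_*^{1/6}\int_{Q_j}\big(|\nabla g|^2+g^2\big).
\]
We fix $s_*$ so small that this implies
\begin{equation}\label{eq-good}
\int_D|\nabla g|^2\ge(C_1+\tau^{-1})\,h\qquad\hbox{at all good times.}
\end{equation}

Next we estimate the measure of the bad times in $\mathcal J=[t_0,t_0+\tau]$. We
may assume that $T(t_0)\not\equiv0$. The function
\[
B(\xi)=\frac CR\int_De^{-|x/R-\xi|/2}\,T(t_0,x,y)\,dxdy
\]
satisfies the assumptions of Lemma~\ref{lem-barrier}, and
$\sum_{\xi\in\Zm}B(\xi)\le Cm(t_0)$. If $t$ is bad, then by \eqref{eq-supS} we have
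$a(t,\xi)(1+E(t,\xi))\ge c$ for some $\xi\in\Zm$. Hence, by
Lemma~\ref{lem-barrier} and by Lemma~\ref{lem-flux} with $\alpha=1$,
\[
|\{t\in\mathcal J:\ t\hbox{ is bad}\}|\le
C\sum_{\xi\in\Zm}B(\xi)\int_{\mathcal J}\big(1+E(t,\xi)\big)dt\le Cm(t_0).
\]
So there exists $m_*>0$ such that, if $m(t_0)\le m_*$, at least half of
$\mathcal J$ consists of good times. In that case \eqref{eq-hm} and
\eqref{eq-good} give
\[
h(t_0+\tau)\le e^{-1}h(t_0),\qquad h(t)\le Ch(t_0)\quad\hbox{for }t\in\mathcal J .
\]
If $m(k\tau)\le m_*$ for $k=0,\dots,n$, it follows that for $t\le(n+1)\tau$
\begin{equation}\label{eq-hdecay}
h(t)\le Ce^{-t/\tau}\sqrt A\,m(0),\qquad m(t)\le C_2m(0),
\end{equation}
with $C$ and $C_2$ independent of $n$. Assume now that $m(0)\le m_*/C_2$. Then, by
induction, \eqref{eq-hdecay} holds for all $t\ge0$.

Since $Mf(T)\le Cg$, the comparison principle and Lemma~\ref{lem-nash} give
$\|g(t+1)\|_\infty\le Ch(t)^{1/2}$. By \eqref{eq-hdecay}, this is less than
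$\theta_0/2$ when $t\ge C\ln(2A)$. From then on $T\le\theta_0$, and $T$ solves the
linear equation. Its integral is finite, so $T\to0$ uniformly by
Lemma~\ref{lem-nash}. $\Box$

\section{Quenching by Navier--Stokes flows}\label{sec-NS}

In this section $(T,u)$ is a Leray--Hopf solution as in Theorem~\ref{thm3}. We
work on the time interval $[0,1]$ and write
\[
\eps=\sigma^{-1},\qquad \lambda=\ln A,\qquad m=e^ML .
\]
Since $T\le1$, the estimate \eqref{eq-main} is trivial for bounded $A$. We may
thus assume that $A$ exceeds a large constant that depends on $\Omega$. We first
bound the energy that buoyancy can supply. We then construct the test flow, and
use it to show that the heat cannot remain concentrated in a few cells $Q_j$.

Because $uT\in L^2_tL^2$, the derivative $T_t$ belongs to $L^2_t(H^1)^*$, and the
chain rule applies. If $\beta\in C^2[0,1]$ with $\beta(0)=\beta'(0)=0$, and
$\zeta$ is smooth and bounded together with its gradient, then
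\begin{equation}\label{eq-chain}
\frac d{dt}\int_D\zeta\beta(T)=\int_D\big(\beta(T)u-\nabla\beta(T)\big)\cdot\nabla\zeta
-\int_D\zeta\beta''(T)|\nabla T|^2+M\int_D\zeta\beta'(T)f(T).
\end{equation}
Testing \eqref{eq-T} with cutoffs in $x$, and using \eqref{eq-chain} with
$\beta=T^2$ and $\zeta=1$, we find that
\begin{equation}\label{eq-basic}
\|T(t)\|_2^2\le\int_DT(t)\le m\quad\hbox{for }0\le t\le1,\qquad
\int_0^1\|T\|_{H^1(D)}^2\,dt\le Cm .
\end{equation}

\subsection{The energy supplied by buoyancy}

The direct bound $\int Tw\le\|T\|_2\|u\|_2$ allows a dissipation of order $A^2$.
The potential energy gives much less.

\begin{lemma}\label{lem-energy}
We have
\[
\eps\sup_{0\le t\le1}\|u(t)\|_2^2+\int_0^1\|\nabla u\|_2^2\,dt\le CAm\lambda^{1/2}.
\]
\end{lemma}
{\bf Proof.} Let $\alpha=1/A$. We first apply \eqref{eq-chain} with $\zeta=1$ and
$\beta(T)=(T+\alpha)\ln(1+T/\alpha)-T$. Here $\beta''=1/(T+\alpha)$,
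$0\le\beta'\le2\lambda$ and $0\le\beta\le2\lambda T$. Hence
\begin{equation}\label{eq-fisher}
\int_0^1I\,dt\le Cm\lambda,\qquad\hbox{where}\quad
I=\int_D\frac{|\nabla T|^2}{T+\alpha}.
\end{equation}
Next, let $\gamma(T)=T^2/(T+\alpha)$. This function is convex,
$0\le\gamma\le T$, and $0\le\gamma'\le2T/(T+\alpha)$. By the Cauchy--Schwarz
inequality,
\[
\int_D|\nabla\gamma(T)|\le I^{1/2}\Big(\int_D\frac{4T^2}{T+\alpha}\Big)^{1/2}
\le2(mI)^{1/2}.
\]
Now we use \eqref{eq-chain} with $\beta=\gamma$ and $\zeta=H-z\ge0$, and drop the
term with $\gamma''$, which has a favorable sign:
\[
\int_D\gamma(T)w\le-\frac d{dt}\int_D(H-z)\gamma(T)+2(mI)^{1/2}+Cm .
\]
Together with \eqref{eq-fisher} this gives
$\int_0^t\int_D\gamma(T)w\le Cm\lambda^{1/2}$ for $t\le1$. The remaining part of
the temperature obeys $(T-\gamma(T))^2\le\alpha T$. By the Poincar\'e inequality,
\[
A\int_D\big(T-\gamma(T)\big)w\le CA(\alpha m)^{1/2}\|\nabla u\|_2
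\le\frac12\|\nabla u\|_2^2+CAm .
\]
We insert both bounds into \eqref{eq-energy}, and recall that
$\eps\|u_0\|_2^2\le Am$. $\Box$

\subsection{A test flow with small strain}

Set $\delta=A^{-1/16}$. Fix a smooth non-increasing function $\hat b$, equal to one
on $(-\infty,1]$ and to zero on $[2,\infty)$, and define Hopf's cutoff
\[
b(y)=\hat b\Big(\frac{\ln r(y)}{\ln\delta}\Big).
\]
Then $b=1$ where $r\ge\delta$, and $b=0$ where $r\le\delta^2$. For large $A$ the
function $b$ is smooth, and
\begin{equation}\label{eq-b}
|\nabla b|\le\frac C{\lambda r},\qquad|\nabla^2b|\le\frac C{\lambda r^2}.
\end{equation}
We will combine \eqref{eq-b} with Hardy's inequality
$\|u/r\|_2\le C\|\nabla u\|_2$, which holds because of the no-slip condition.

Given a function $\psi(x)$, put $\Theta=\psi+\frac12z^2\psi''$ and define the
divergence free field
\begin{equation}\label{eq-phi}
\varphi[\psi]=-\partial_z(b\Theta)\,\be_1+\partial_x(b\Theta)\,\be
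=b\,\Phi[\psi]-\Theta\,\partial_zb\;\be_1,
\end{equation}
where
\[
\Phi[\psi]=-z\psi''\,\be_1+\big(\psi'+\tfrac12z^2\psi'''\big)\,\be .
\]
One may think of $\Phi$ as the displacement of a beam whose axis is lifted by
$\psi'(x)$ and whose cross-sections rotate with the axis. The rotation is what
removes the term $\psi''$ from the strain.

\begin{lemma}\label{lem-test}
Let $u\in H^1_0(D)$ be divergence free, and let $\psi\in H^6(\Rm)$. Then
\begin{align}
\Big|\int_D(u\otimes u):\nabla\varphi[\psi]\Big|&\le
C\Big(\|\psi'''\|_\infty+\|\psi''''\|_\infty+\lambda^{-1}\|\psi\|_{W^{3,\infty}}\Big)
\|\nabla u\|_2^2,\label{eq-t1}\\
\Big|\int_Du\cdot\varphi[\psi]\Big|&\le
C\Big(\|\psi''\|_2+\|\psi'''\|_2+\delta^{1/2}\|\psi\|_{H^3}\Big)\|\nabla u\|_2,
\label{eq-t2}\\
\|\varphi[\psi]\|_{H^1(D)}&\le CA^{1/4}\|\psi\|_{H^4}.\label{eq-t3}
\end{align}
\end{lemma}
{\bf Proof.} A direct computation gives
\[
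(u\otimes u):\nabla\Phi=z\psi'''\,(w^2-u_1^2)+\tfrac12z^2\psi''''\,u_1w .
\]
Every other term in $(u\otimes u):\nabla\varphi$ contains a derivative of $b$. By
\eqref{eq-b}, these terms are bounded by
$C\lambda^{-1}\|\psi\|_{W^{3,\infty}}|u|^2/r^2$. Now \eqref{eq-t1} follows from
the Poincar\'e and Hardy inequalities.

To prove \eqref{eq-t2}, observe that
\[
\Phi=\nabla(z\psi')-2z\psi''\,\be_1+\tfrac12z^2\psi'''\,\be,
\]
and that $u$ is orthogonal to the gradient. Thus
$|\int u\cdot\Phi|\le C(\|\psi''\|_2+\|\psi'''\|_2)\|u\|_2$. The difference
$\varphi-\Phi$ vanishes where $r>\delta$, and elsewhere it is bounded by
$Cr^{-1}\sum_{j\le3}|\psi^{(j)}|$. The set $\{r\le\delta\}\subset\Omega$ has
measure at most $C\delta$. Hardy's inequality therefore gives
$|\int u\cdot(\varphi-\Phi)|\le C\delta^{1/2}\|\psi\|_{H^3}\|\nabla u\|_2$.

Finally, $b$ and its first two derivatives are bounded by
$C\delta^{-4}=CA^{1/4}$, which gives \eqref{eq-t3}. $\Box$

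\subsection{The interaction inequality}

Let $\mu_j(t)=\int_{Q_j}T$ be the heat content of the cell $Q_j$. The following
estimate is the core of the proof.

\begin{lemma}\label{lem-inter}
We have
\[
\int_0^1\sum_{j\in\Zm}\mu_j(t)^2\,dt\le C(1+\eps)\,m^2\lambda^{-1/10}.
\]
\end{lemma}
{\bf Proof.} Let $R=\lambda^{2/5}$, and consider the kernel
\[
k(x)=R\tanh(x/R)\,\sech(x/R^2).
\]
It satisfies
\begin{equation}\label{eq-k1}
k'(x)\ge c\,\mathbf 1_{\{|x|\le1\}}-R^{-1},\qquad \|k\|_2\le CR^2,
\end{equation}
and, by the Leibniz rule,
\begin{equation}\label{eq-k2}
\|k^{(j)}\|_\infty\le C_jR^{1-j}\quad(j\ge0),\qquad
\|k^{(j)}\|_2\le C_jR^{3/2-j}\quad(j\ge1).
\end{equation}
Let $\rho(t,x)=\int_\Omega T\,dy$ and $\psi=k*\rho$. Since $\|\rho\|_1\le m$,
\begin{equation}\label{eq-psi}
\|\psi^{(j)}\|_\infty\le CmR^{1-j}\quad(0\le j\le4),\qquad
\|\psi\|_{H^4}\le CmR^2 .
\end{equation}
Integrating \eqref{eq-T} over the cross-section, we get
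$\rho_t=-J_x+\rho_{xx}+q$, where
\[
J=\int_\Omega u_1T\,dy,\qquad q=M\int_\Omega f(T)\,dy .
\]
By \eqref{eq-basic}, $\|J\|_1\le Cm^{1/2}\|\nabla u\|_2$ and $\|q\|_1\le Mm$. Thus
$\psi_t=-k'*J+k''*\rho+k*q$ satisfies
\begin{equation}\label{eq-psit}
\begin{split}
\|\psi_t''\|_2+\|\psi_t'''\|_2&\le CR^{-3/2}m^{1/2}\|\nabla u\|_2+Cm,\\
\|\psi_t\|_{H^3}&\le CR^2\big(m^{1/2}\|\nabla u\|_2+m\big).
\end{split}
\end{equation}
In the same way, $\psi\in H^1(0,1;H^s(\Rm))$ for every $s$. The field
$\varphi=\varphi[\psi]$ vanishes near $\partial D$, and it is the limit of
compactly supported fields of the same form. It is therefore an admissible test
function in \eqref{eq-NS}, and
\begin{equation}\label{eq-weak}
\begin{split}
A\int_0^1\!\!\int_DT\varphi\cdot\be={}&\eps\Big[\int_Du\cdot\varphi\Big]_{t=0}^{t=1}
+\int_0^1\!\!\int_D\nabla u:\nabla\varphi\\
&-\eps\int_0^1\!\!\int_D(u\otimes u):\nabla\varphi
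-\eps\int_0^1\!\!\int_Du\cdot\varphi[\psi_t].
\end{split}
\end{equation}

We begin with the left side. We have
$\varphi\cdot\be=b(\psi'+\frac12z^2\psi''')$, and by \eqref{eq-k1}
\[
\int_DT\psi'=\iint\rho(x)\rho(x')k'(x-x')\,dxdx'\ge c\sum_j\mu_j^2-\frac{m^2}R .
\]
The term with $\psi'''$ contributes at most $Cm^2R^{-2}$ in absolute value, and
\[
\int_DT(1-b)|\psi'|\le C\delta^{1/2}\|T\|_2\|\psi'\|_2\le C\delta^{1/2}R^2m^{3/2}.
\]
Since $m\ge1$, we conclude that
\begin{equation}\label{eq-left}
\int_DT\varphi\cdot\be\ge c\sum_j\mu_j^2-Cm^2\big(R^{-1}+\delta^{1/2}R^2\big).
\end{equation}

The right side of \eqref{eq-weak} is estimated with the help of
Lemma~\ref{lem-energy}. By \eqref{eq-t3} and \eqref{eq-psi}, its first two terms
together are bounded by
\begin{equation}\label{eq-r1}
C(1+\eps^{1/2})(Am\lambda^{1/2})^{1/2}A^{1/4}mR^2
\le C(1+\eps)Am^2\cdot A^{-1/4}\lambda^{1/4}R^2 .
\end{equation}
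By \eqref{eq-t1} and \eqref{eq-psi}, the Reynolds stress term is bounded by
\begin{equation}\label{eq-r2}
C\eps m\Big(\frac1{R^2}+\frac R\lambda\Big)\int_0^1\|\nabla u\|_2^2\,dt
\le C\eps Am^2\lambda^{1/2}\Big(\frac1{R^2}+\frac R\lambda\Big).
\end{equation}
By \eqref{eq-t2} and \eqref{eq-psit}, the last term is bounded by
\begin{equation}\label{eq-r3}
\begin{split}
&C\eps\int_0^1\Big[\big(R^{-3/2}+\delta^{1/2}R^2\big)m^{1/2}\|\nabla u\|_2^2
+R^2m\|\nabla u\|_2\Big]dt\\
&\qquad\le C\eps Am^2\Big[\lambda^{1/2}\big(R^{-3/2}+\delta^{1/2}R^2\big)
+A^{-1/2}\lambda^{1/4}R^2\Big].
\end{split}
\end{equation}
We insert \eqref{eq-left}--\eqref{eq-r3} into \eqref{eq-weak} and divide by $A$.
The terms that contain $\delta^{1/2}$ or a negative power of $A$ decay faster than
any power of $\lambda$. The others are
\[
R^{-1}=\lambda^{-2/5},\qquad \lambda^{1/2}R^{-2}=\lambda^{-3/10},\qquad
\lambda^{-1/2}R=\lambda^{1/2}R^{-3/2}=\lambda^{-1/10}.
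\]
This proves the lemma. $\Box$

\medskip\noindent
{\it Remark.} The correction $\frac12z^2\psi''$ in $\Theta$ is essential. Without
it, the factor $R^{-2}$ in \eqref{eq-r2} would be replaced by $R^{-1}$. The best
choice $R=\lambda^{1/2}$ would then only cancel the loss in
Lemma~\ref{lem-energy}, and no decay would result.

\subsection{Proof of Theorem \ref{thm3}}

By the H\"older and Sobolev inequalities,
\[
\int_{Q_j}T^2\le\mu_j^{2/3}\|T\|_{L^4(Q_j)}^{4/3}\le
C\mu_j^{2/3}\|T\|_{H^1(Q_j)}^{4/3}.
\]
We sum over $j$, integrate in time, and use H\"older's inequality once more.
Lemma~\ref{lem-inter} and \eqref{eq-basic} then give
\[
\int_0^1\|T\|_2^2\,dt\le
C\Big(\int_0^1\sum_j\mu_j^2\,dt\Big)^{1/3}\Big(\int_0^1\|T\|_{H^1(D)}^2\,dt\Big)^{2/3}
\le C\Big(\frac{(1+\eps)m^4}{\lambda^{1/10}}\Big)^{1/3}.
\]
Hence there is a time $t_*\in(0,1)$ at which $\|T(t_*)\|_2^2$ does not exceed the
right side. The comparison principle and Lemma~\ref{lem-nash} yield
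\[
\|T(2)\|_\infty\le e^M\|T(t_*+1)\|_\infty\le C\|T(t_*)\|_2,
\]
and this is \eqref{eq-main}.

If $\ln A\ge C(1+\eps)^{10}L^{40}$ with a sufficiently large $C$, then
$T(2)\le\theta_0$ everywhere in $D$. So $T\le\theta_0$ for all $t\ge2$, and the
reaction term vanishes from then on. Since $\int_DT(2)\le e^{2M}L$,
Lemma~\ref{lem-nash} gives $\|T(t)\|_\infty\le CLt^{-1/2}$ for $t\ge3$. The proof
of Theorem~\ref{thm3} is complete. $\Box$

\end{document}
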